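\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\numberwithin{equation}{section}

\title{Graphs that the Weisfeiler-Leman algorithm cannot distinguish\\ differ by a solvable twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known graphs of large Weisfeiler-Leman dimension descend from the construction of Cai, F\"urer and Immerman. In that construction two graphs share a vertex set on which an abelian group acts, and the elements of this group suffice to hide the difference between the graphs. Neuen and Schweitzer asked for conceptually different constructions.

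We show that every construction has this form, provided that abelian groups are replaced by solvable ones and some loss in the dimension is allowed. Suppose that two $n$-vertex graphs are not distinguished in dimension $k^2(\log n)^c$, where $c$ is an absolute constant. Then their vertex sets can be identified so that Duplicator wins the bijective $k$-pebble game using only elements of one solvable permutation group. A single group works for a whole equivalence class of graphs. No assumption is made on degrees, color classes or automorphisms, so the theorem applies in particular to rigid graphs.
\end{abstract}

\section{Introduction}

The $k$-dimensional Weisfeiler-Leman algorithm is the standard yardstick for combinatorial approaches to graph isomorphism. Cai, F\"urer and Immerman~\cite{cfi} showed that it needs linear dimension to distinguish certain graphs. Their CFI graphs encode systems of linear equations over $\mathbb{F}_2$ that are locally consistent but have no solution. The same idea underlies the rigid multipedes of Gurevich and Shelah~\cite{GS96}, which Neuen and Schweitzer~\cite{NS} turned into exponential lower bounds for individualization-refinement algorithms.

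At the end of their paper, Neuen and Schweitzer observe that every known construction of graphs of large Weisfeiler-Leman dimension rests on the CFI construction, and they ask for a conceptually different one. Later work has varied the underlying group. There are constructions from coset constraints~\cite{BG15}, constructions over $\mathbb{Z}_{2^i}$~\cite{Lichter}, and constructions that combine two primes~\cite{LP}. The recent strongly regular graphs of logarithmic dimension also arise from affine spaces over $\mathbb{F}_2$~\cite{DGMN}. This leaves the question of whether the algorithm can fail for some other reason.

The common feature of the hard examples is most easily seen in the bijective pebble game, which characterizes the algorithm. In principle Duplicator may answer with any of the $n!$ bijections between the two graphs. On CFI graphs she only needs bijections that flip pairs of vertices, and these come from a fixed abelian group. Combining gadgets in layers replaces this group by a solvable one.

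In this paper we prove a converse for arbitrary graphs. If two $n$-vertex graphs are not distinguished in dimension $k^2(\log n)^c$, then after a suitable identification of their vertex sets Duplicator wins the $k$-pebble game within one solvable permutation group (Theorem~\ref{thm:main}). All nonabelian simple groups can thus be removed from her strategy at the same time, however many of them occur and however they are nested. The same holds for large sets of interchangeable vertices and for highly regular configurations that have no automorphisms at all. In this sense the question of Neuen and Schweitzer has a negative answer. The theorem does not reduce the group to an abelian one, and it says nothing about dimensions below a fixed power of $\log n$.

For constraint satisfaction over a fixed finite domain, linear equations are known to be the only obstacle to local consistency methods. This was conjectured by Feder and Vardi~\cite{FV} and proved by Barto and Kozik~\cite{BK}. For graphs of bounded color class size, Luks~\cite{Luks86} exploited that nonabelian simple factors are either independent or linked in pairs. In both settings the local domains are part of the input. A general graph comes with no such domains, and they may be neither small nor fixed by the maps under consideration. The quasi-polynomial isomorphism tests of Babai~\cite{Babai16} and their recent improvements, such as~\cite{HJ}, do handle general graphs. However, they compute actual isomorphisms and do not describe graphs that merely look isomorphic. Pebble games restricted to a group were used for lower bounds by Dawar and Wilsenach~\cite{DW}.

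Our proof extracts finite groups from the winning positions of the game. We first show that a primitive class of positions either is fixed pointwise by a few pebbles or is governed by a large, fully symmetric set. For permutation groups this dichotomy follows from Cameron's theorem~\cite{Cameron}, and it is close in spirit to Babai's Split-or-Johnson routine~\cite{Babai16}. Having no group to start from, we prove it directly. For this we use random bases as in~\cite{Babai81}, the entropy bound for random walks as in~\cite{BDKY}, and supports as in~\cite{AD}. The geometric part of the argument is modeled on the coordinatization theory of Cherlin, Harrington and Lachlan~\cite{CHL}.

The dichotomy gives each vertex a short system of coordinates. We then show that the nonabelian coordinates of different vertices interact only by being equal. This lets us number all large symmetric sets and, as in the Frattini argument, choose Sylow subgroups in all other nonabelian simple factors. Duplicator can respect these choices, and the freedom that remains to her is solvable.

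\section{Preliminaries}

\subsection{Graphs and groups}

Graphs are finite and simple, and they may carry vertex colors. Logarithms are to base~$2$, and $[r]=\{1,\dots,r\}$. The \emph{density} of a subset of a finite set $M$ is its size divided by $|M|$. We rely on three results on finite groups.

\begin{theorem}\label{thm:groups}\leavevmode
\begin{enumerate}
\item\label{it:dm} (\cite[Theorem 5.2B]{DM}) Let $r>8$ and $1\le j\le r/4$, and let $\Delta\le\Sym(r)$ have index less than $\binom rj$. Then there is a set $J$ of fewer than $j$ points such that $\Delta$ contains every even permutation fixing $J$ pointwise.
\item\label{it:wielandt} (\cite{Wielandt}) A $t$-transitive group of degree $N$ with $t\ge 3\log N$ contains $\Alt(N)$.
\item\label{it:ft} (\cite{FT}) Groups of odd order are solvable. Hence the normalizer of a Sylow $2$-subgroup of a finite group is solvable.
\end{enumerate}
\end{theorem}

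We also use two elementary facts. A subdirect product of two nonabelian simple groups is either their direct product or the graph of an isomorphism. For $j\ge7$, the subgroups of index $j$ in $\Alt(j)$ are the point stabilizers.

\subsection{The Weisfeiler-Leman algorithm}

Write $G\simeq_k H$ if the $k$-dimensional Weisfeiler-Leman algorithm does not distinguish $G$ and $H$. We only need the following description of this relation.

\paragraph{Pebble games.} The \emph{bijective $k$-pebble game} $\BP_k(G,H)$ is played with $k$ pairs of pebbles, initially off the board. In each round Spoiler lifts a pair and Duplicator chooses a bijection $f\colon V(G)\to V(H)$. Spoiler then places the pair on $v$ and $f(v)$ for a vertex $v$ of his choice. He wins as soon as the pebbles fail to define a partial isomorphism. Duplicator wins if this never happens.

\begin{theorem}[\cite{cfi,Hella}]\label{thm:game}
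$G\simeq_k H$ if and only if Duplicator wins $\BP_{k+1}(G,H)$.
\end{theorem}

\section{Solvable twists}\label{sec:twists}

\begin{definition}
Let $G$ and $H$ be graphs on the same vertex set $V$ and let $\Gamma\le\Sym(V)$. We call $H$ a \emph{$(k,\Gamma)$-twist} of $G$ if Duplicator has a winning strategy in $\BP_k(G,H)$ that only uses bijections from $\Gamma$.
\end{definition}

A CFI graph and its twisted companion are an example in which $\Gamma$ is an elementary abelian $2$-group. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that the following holds for all $n\ge4$ and $k\ge1$. Let $\mathcal G$ be a set of pairwise non-isomorphic $n$-vertex graphs with $G\simeq_K H$ for all $G,H\in\mathcal G$, where $K\ge k^2(\log n)^c$. Then the graphs can be relabeled to have a common vertex set $V$, and there is a solvable group $\Gamma\le\Sym(V)$, such that any two of them are $(k,\Gamma)$-twists of each other.
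\end{theorem}

Since every twist is a strategy in the ordinary game, the theorem characterizes large Weisfeiler-Leman dimension up to the stated loss.

\begin{corollary}
Let $G$ be a graph with $n\ge 4$ vertices and let $k\ge2$. If $G$ is not identified in some dimension $K\ge k^2(\log n)^c$, then it has a non-isomorphic $(k,\Gamma)$-twist with $\Gamma$ solvable. Conversely, if it has such a twist, then it is not identified in dimension $k-1$.
\end{corollary}

Throughout the proof we set $\ell=\lceil\log n\rceil+100$. The rest of this section sets up a language for reasoning about winning positions as if they came from a group.

\paragraph{Type systems.} A \emph{$K$-system} consists of finitely many finite sets, called \emph{universes}, and an equivalence relation $\equiv$ on tuples of length at most $K$, each taken from a single universe. We require the following.
\begin{itemize}
\item[(T1)] The empty tuples of all universes are equivalent. Equivalent tuples have the same length and equality pattern. They stay equivalent when entries are permuted, repeated or deleted in the same way.
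\item[(T2)] If $\bar a\equiv\bar b$ have length less than $K$, there is a bijection $f$ between their universes with $\bar ax\equiv\bar bf(x)$ for all $x$.
\end{itemize}
The equivalence classes are the \emph{types}, and $\tp(\bar a)$ denotes the type of $\bar a$. By Theorem~\ref{thm:game}, the positions from which Duplicator wins the $K$-pebble game form a $K$-system on the vertex sets of the graphs in $\mathcal G$.

\paragraph{Objects.} Consider an equivalence relation on the $w$-tuples of a universe that is a union of types of $2w$-tuples. Its equivalence classes are called \emph{objects}, and their members are \emph{representatives}. Elements and tuples of objects are regarded as objects. Two tuples of objects have the same type if they have representatives of the same type. By (T2), each representative of the one then has a counterpart for the other. Counting representatives gives the basic counting property:
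\begin{equation}\label{eq:count}
\text{if } A\equiv A', \text{ then } |\{x\mid \tp(Ax)=\tau\}|=|\{x\mid \tp(A'x)=\tau\}| \text{ for every type }\tau.
\end{equation}

For a tuple $A$ of objects, the \emph{class} of $x$ over $A$ is $[x/A]=\{x'\mid Ax'\equiv Ax\}$. Its members are the \emph{conjugates} of $x$ over $A$. By \eqref{eq:count},
\begin{equation}\label{eq:product}
|[xy/A]|=|[x/A]|\cdot|[y/Ax]|=|[y/A]|\cdot|[x/Ay]|.
\end{equation}
In particular, $[x/A]$ remains a single class over $Ay$ if and only if $[y/A]$ remains a single class over $Ax$.

A set or relation is \emph{definable} over $A$ if it is a union of classes over $A$. We write $\dcl(A)$ for the objects whose class is a singleton. By \eqref{eq:count}, relations obtained from definable ones by counting are again definable. If $A\equiv A'$, every set definable over $A$ has a counterpart over $A'$. Such a set can itself be viewed as an object: identify two representatives of the type of $A$ if they define the same set. A class with at least two members is \emph{primitive} over $A$ if it carries no nontrivial equivalence relation definable over $A$.

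\paragraph{Bases and groups.} Let $N$ be definable over $A$. A \emph{base} of $N$ is a tuple $\bar b$ from $N$ with $N\subseteq\dcl(A\bar b)$. Given a base $\bar b$ and a conjugate $\bar b'$, each $x\in N$ has a unique $x'$ with $A\bar bx\equiv A\bar b'x'$. The map $x\mapsto x'$ is a permutation of $N$. It preserves the types of all tuples over $A$, because \eqref{eq:count} provides an image for each tuple and the entries of this image are forced.

These permutations form a group $\Gamma(N/A)$. It acts regularly on $[\bar b/A]$, and its orbits on tuples are exactly the classes over $A$. Likewise, if $A\equiv A'$, every image of the base determines a type-preserving bijection from $N$ to its counterpart.

A class $D$ is \emph{normal} over $A$ if each of its members is a base. For example, the class of a base is normal. We record two consequences.
\begin{itemize}
\item[(G1)] Let $N$ have a base, let $D$ be normal over $A$, and let $d\in D$. Then $\Gamma(N/Ad)$ is a normal subgroup of $\Gamma(N/A)$, and the factor group is a quotient of $\Gamma(D/A)$. Indeed, $\Gamma(N\cup D/A)$ is a subdirect product of the two groups, and the stabilizer of $d$ is its kernel on $D$.
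\item[(G2)] Let $D$ be normal over $A$, let $d\in D$, and let $\Gamma(D/A)=\Gamma_0\rhd\dots\rhd\Gamma_t=1$ be a composition series. View the orbit $\Gamma_id$ as an object $e_i\in\dcl(Ad)$. Then the class of $e_i$ over $Ae_1\dots e_{i-1}$ is normal with group $\Gamma_{i-1}/\Gamma_i$, and $e_t$ defines $d$.
\end{itemize}

\paragraph{The number of pebbles.} Each argument below is valid once $K$ is a sufficiently large constant multiple of the number of elements needed to represent the objects it considers simultaneously. We note these numbers as we go along and add them up at the end of Section~\ref{sec:removal}. The results of Sections~\ref{sec:generic}--\ref{sec:primitive} hold in every type system, and we apply them to two different ones.

\section{Bases and generic tuples}\label{sec:generic}

We begin by showing that an object with few conjugates can single out only a few entries of a symmetric tuple.

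\begin{lemma}\label{la:symmetric}
Let $\bar t$ be a tuple of $r$ objects all of whose rearrangements have the same type over~$A$. Suppose $|[y/A]|\le2^s$, where $s\ge1$ and $r>4(s+1)$. Then there is $J\subseteq[r]$ with $|J|\le s$ such that the type of $y\bar t$ over $A$ is unchanged by even permutations of the positions outside $J$.
\end{lemma}

\begin{proof}
For every rearrangement $\bar t'$ there is $y'\in[y/A]$ with $Ay\bar t'\equiv Ay'\bar t$. So the permutations that preserve the type form a subgroup of index at most $2^s<\binom r{s+1}$. Apply Theorem~\ref{thm:groups}(\ref{it:dm}).
\end{proof}

Let $M$ be a class over $A$ with at least two members. A type of $r$-tuples is \emph{generic} if it has density at least $9/10$ in $M^r$. There is at most one such type, so it is invariant under rearrangement. Its tuples have distinct entries.

\begin{lemma}\label{la:entropy}
Let $M$ be primitive over $A$ with $|M|\le2^\ell$, and let $r\ge1$. Then $M$ has a base of length at most $860r^2\ell^3$, or there is a generic type of $r$-tuples.
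\end{lemma}

\begin{proof}
Let $T\in M^r$ be uniformly random, and put $\rho=1/(430r\ell^2)$. Say that $T$ \emph{separates} $u$ and $v$ if they lie in different classes over $AT$. If every pair of distinct members is separated with probability at least $\rho$, then by the union bound $2\ell/\rho$ independent copies of $T$ form a base with positive probability.

Otherwise the pairs of some type $R$ are separated with probability less than $\rho$. The graph on $M$ with edge relation $R\cup R^{-1}$ is regular. It is connected, since its components are definable. Let $X_0,X_1,\dots$ be the lazy random walk on it, with $X_0$ uniform, and let $P$ be its transition matrix. The entries of $P^t$ depend only on the types of pairs.

We first bound the total variation distance $\sigma_t$ between $P^t(u,\cdot)$ and $P^t(v,\cdot)$, which is the same for all edges $uv$. The entropy $H_t$ of $P^t(u,\cdot)$, measured in nats, does not depend on $u$ and is at most~$\ell$. The difference $H_{t+1}-H_t$ equals the mutual information $I(X_1;X_{t+1}\mid X_0)$. It is therefore non-increasing in $t$, and so it is at most $\ell/(t+1)$. By Pinsker's inequality,
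\[\E\,\|P^t(X_1,\cdot)-P^{t+1}(X_0,\cdot)\|_{\mathrm{TV}}^2\le\frac{\ell}{2(t+1)}.\]
With probability $1/2$ we have $X_1=X_0$, and otherwise $X_1$ is a random neighbor of $X_0$. The triangle inequality now gives $\sigma_t^2\le2\ell/(t+1)$.

Fix $T$. Let $\delta_T$ be the fraction of edges that $T$ separates, and let $1-\gamma_T$ be the largest density of a class over $AT$. There is a union of such classes whose indicator function $g$ satisfies $\Var g\ge3\gamma_T/16$. If $\gamma_T\le1/2$ take the largest class, and otherwise take a union of density between $1/4$ and $3/4$.

The function $g_t=P^tg$ is constant on the classes over $AT$, and it changes by at most $\sigma_t$ along an edge. Hence
\[\Var g_t-\Var g_{t+1}\le 2\langle g_t,(1-P)g_t\rangle=\E\,(g_t(X_0)-g_t(X_1))^2\le\frac{\delta_T\,\ell}{t+1}.\]
The spectral gap of a lazy walk on a connected regular graph is at least $1/(2|M|^3)$. So $\Var g_t\le\frac12\Var g$ for $t=|M|^3$. Summing over smaller $t$ yields $\Var g\le8\delta_T\ell^2$, and thus
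\[\E\,\gamma_T\le43\ell^2\,\E\,\delta_T\le\frac1{10r}.\]

The same bound holds for every prefix of $T$. For each type of a proper prefix, choose a largest class over it. With probability at least $9/10$, each entry of $T$ lies in the class chosen over the preceding entries. All tuples with this property have the same type.
\end{proof}

\begin{lemma}\label{la:dominant}
Suppose $M$ has a generic type of $r$-tuples over $A$, with $r$ even. Let $|[y/A]|\le2^s$, where $s\ge1$ and $r>4(s+1)$. Then some class over $Ay$ has density at least $1-4s/r$ in $M$.
\end{lemma}

\begin{proof}
Let $1-\gamma$ be the largest density of a class. Split a random $r$-tuple into $r/2$ pairs. Independently, each pair meets two different classes with some probability $p\ge\gamma$. If the tuple is generic, then by Lemma~\ref{la:symmetric} this happens for at most $s$ pairs. A binomial variable is at least the integer part of its mean with probability at least $1/2$. Hence $pr/2<s+1\le 2s$.
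\end{proof}

\section{Giants}\label{sec:giants}

A class $\Omega$ is \emph{$r$-transitive} over $A$ if all $r$-tuples of distinct members have the same type over $A$.

\begin{definition}
A \emph{giant} over $A$ is a $3\ell$-transitive class $\Omega$ with $4\ell\le|\Omega|\le2^\ell$. Its members are called \emph{points}. Two giants are \emph{linked} over $A$ if there is a bijection between them that is definable over $A$.
\end{definition}

If a giant has a base, its group contains the alternating group by Theorem~\ref{thm:groups}(\ref{it:wielandt}). The next lemma shows that the other giants behave in the same way. Its proof considers $O(r^2\ell^5)$ points.

\begin{lemma}\label{la:transitive}
A giant $\Omega$ is $r$-transitive for every $r\le|\Omega|-2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{la:entropy} with $r'=40r\ell$. If there is a base we are done. So assume that there is a generic type of $r'$-tuples. The types of its prefixes are generic as well.

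Suppose that $j\le r$ is least such that some tuple $y=(t_1,\dots,t_{j-1},w)$ of distinct points is not generic. Then $j>3\ell$. By Lemma~\ref{la:dominant}, some class $D$ over $Ay$ has density at least $9/10$. The points that extend a given $(j-1)$-subtuple of $y$ to a generic tuple also have density at least $9/10$. So they include all of $D$.

Choose $t_j,\dots,t_{r'}$ at random. With positive probability, $\bar t$ is generic and at least half of the new entries lie in $D$. Fix such a choice and apply Lemma~\ref{la:symmetric} to $w$ and $\bar t$, obtaining $J$ with $|J|\le\ell$. There are $i<j$ and $i'\ge j$ outside $J$ with $t_{i'}\in D$. Some even permutation of the positions outside $J$ exchanges $i$ and $i'$ and fixes all other positions below $j$. Hence replacing $t_i$ by $t_{i'}$ does not change the type of $y$. But the resulting tuple is generic, a contradiction.
\end{proof}

\begin{lemma}\label{la:support}
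Let $\Omega$ be a giant over $A$, let $|[y/A]|\le2^s$ with $s\ge1$, and suppose $|\Omega|\ge40s\ell^2$. Then there is $Z\subseteq\Omega$ with $|Z|\le s$ such that $\Omega\setminus Z$ is a giant over $Ay$.
\end{lemma}

\begin{proof}
Let $r=6(s+1)\ell$. By Lemmas~\ref{la:transitive} and~\ref{la:symmetric}, from any $r$ distinct points we can delete at most $s$ so that all $3\ell$-tuples of distinct remaining points have the same type over $Ay$. So some class $\Omega'$ over $Ay$ has more than $s$ points. At most $s$ points lie outside it, since otherwise we could choose $s+1$ points inside and $s+1$ points outside.

Let $\tau$ and $\tau'$ be types over $Ay$ of $3\ell$-tuples of distinct points of $\Omega'$. In a random tuple of either type, each entry is uniform in $\Omega'$. As $|\Omega'|>(2s+1)(3\ell)^2$, we can greedily choose $2(s+1)$ pairwise disjoint tuples, $s+1$ of each type. One of each type survives the deletion of $s$ points, so $\tau=\tau'$.
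\end{proof}

We call $Z$ the \emph{support} of $y$ in $\Omega$, and $\Omega\setminus Z$ the \emph{remainder} of $\Omega$ over $Ay$. More generally, a remainder of $\Omega$ over a larger parameter tuple is a giant over that tuple containing more than half of $\Omega$. Every set definable over $Ay$ with at most $|\Omega|/2$ points lies in the support. A link between two giants restricts to a link between their remainders. The proof of the lemma considers $O(s^2\ell^7)$ points.

\begin{lemma}\label{la:link}
Let $\Omega$ and $\Omega'$ be giants over $A$ with at least $40\ell^3$ points. If they are not linked, then every $x\in\Omega$ has empty support in $\Omega'$. If they are linked by $\beta$, then the support of $x$ is $\{\beta(x)\}$. In particular, the link is unique.
\end{lemma}

\begin{proof}
The supports $Z(x)$ have a common size $z\le\ell$. Suppose $z\ge1$. All $z$-subsets of $\Omega'$ are conjugate, so each of them occurs as some $Z(x)$. If $z\ge2$, then some pairs of distinct points of $\Omega$ have disjoint supports and others have intersecting supports. This contradicts $2$-transitivity. So $z=1$, and $Z$ is a definable map onto $\Omega'$. It is injective because $\Omega$ is primitive. Conversely, any link $\beta$ satisfies $\beta(x)\in Z(x)$.
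\end{proof}

Let $D$ be a normal class over $A$ with group $\Alt(j)$, where $4\ell\le j\le2^\ell$. View each of the $j$ subgroups of index $j$ as an object, namely as its orbit partition on $D$. These objects form a giant $\Omega_D\subseteq\dcl(Ad)$ for $d\in D$. It stays a giant over any parameters over which $D$ stays a single class.

\begin{lemma}\label{la:kill}
Let $\Omega$ be a giant and $D$ a normal class over $A$, and let $d\in D$. Then $\Omega$ is a giant over $Ad$, or $\Omega\subseteq\dcl(Ad)$. In the second case we say that $D$ \emph{kills} $\Omega$. Then $\Gamma(\Omega/A)\ge\Alt(\Omega)$ is a quotient of $\Gamma(D/A)$. If moreover $\Gamma(D/A)$ is simple, then it is isomorphic to $\Alt(\Omega)$, and $\Omega$ is linked to $\Omega_D$.
\end{lemma}

\begin{proof}
Let $\bar x$ be a tuple of fewer than $3\ell$ distinct points. The partition of the other points into classes over $A\bar xd$ is the same for all $d\in D$, so it is definable over $A\bar x$. By Lemma~\ref{la:transitive} these points form a $2$-transitive class over $A\bar x$. Hence the partition has one part or is discrete.

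If it has one part for every $\bar x$, then $\Omega$ is a giant over $Ad$. Otherwise $\Omega\cup D$ has a base. Its group induces at least $\Alt(\Omega)$ on $\Omega$. The kernel on $D$ is normal, so on $\Omega$ it induces either at least $\Alt(\Omega)$ or the trivial group. These are the two cases of the lemma. In the last assertion, the link maps each point to its stabilizer.
\end{proof}

Adding parameters does not create new links.

\begin{lemma}\label{la:descent}
Let $\Omega$ and $\Omega'$ be giants over $A$ with at least $80s\ell^2$ points, where $s\ge\ell$. Suppose that $|[y/A]|\le2^s$, or that $[y/A]$ is normal and kills neither giant. If the remainders over $Ay$ are linked, then $\Omega$ and $\Omega'$ are linked over $A$.
\end{lemma}

\begin{proof}
For $y'\in[y/A]$ let $\beta_{y'}$ be the corresponding link. In the normal case all $\beta_{y'}$ are definable over $Ay$. They coincide by uniqueness, so they are definable over $A$.

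In the other case, for conjugates $y'$ and $y''$, both $\beta_{y'}$ and $\beta_{y''}$ restrict to links between the remainders over $Ay'y''$. So they agree on all but $2s$ points. By averaging, there are $x\in\Omega$ and $x'\in\Omega'$ such that $\beta_{y'}(x)=x'$ for more than half of all $y'$. Then $x'\in\dcl(Ax)$, and Lemma~\ref{la:link} gives a link over $A$.
\end{proof}

\section{Primitive classes}\label{sec:primitive}

We now show that giants are the only reason why a primitive class can lack a short base.

\begin{theorem}\label{thm:primitive}
Let $M$ be primitive over $A$ with $|M|\le2^{\ell-1}$, and let $m\ge\ell^8$ be an integer. Then one of the following holds.
\begin{enumerate}
\item[(a)] $M$ has a base of length at most $m^4$.
\item[(b)] There is a set $L$ of at most $\ell$ objects, definable over $A$, with the following property. For each $u\in M$ there are $\lambda\in L$ and a giant $\Omega$ over $A\lambda$ such that $|\Omega|\ge m$ and $u$ has nonempty support in $\Omega$. The object $\lambda$ and each point of $\Omega$ are definable over $A$ from $8\ell^2$ members of $M$.
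\end{enumerate}
\end{theorem}

The proof first finds a giant over some auxiliary parameters and then removes these parameters. It considers $O(m^4)$ members of $M$ at a time.

\begin{proof}
We omit $A$ from the notation. Apply Lemma~\ref{la:entropy} with $r=64\ell^3m$. Since $860r^2\ell^3\le m^4$, we may assume that there is a generic type of $r$-tuples. Put $\varepsilon=1/(2m)$. By Lemma~\ref{la:dominant}, over every $P$ with at most $2^{8\ell^3}$ conjugates there is a class $M(P)\subseteq M$ of density at least $1-\varepsilon$. If $Q$ extends $P$, then $M(Q)\subseteq M(P)$. Call $x$ \emph{active} over $P$ if $M(Px)\ne M(P)$. This depends only on the class of $x$ over $P$.

A \emph{quotient class} over $P$ is a class whose members are pairwise disjoint nonempty subsets of~$M$. We consider sequences $P$ in which each entry belongs to a quotient class over its predecessors. Start with the empty sequence $P$ and with $C=M$, viewed as a set of singletons. This class is active. As long as some extension of $P$ by at most $7\ell$ entries has an active quotient class of size at most $|C|/2$, replace $P$ and $C$ by this extension and this class. The process stops after fewer than $\ell$ rounds. So the final $P$ has at most $7\ell^2$ entries and at most $2^{7\ell^3}$ conjugates.

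\begin{claim}\label{cl:giant}
$C$ is a giant over $P$ with $|C|\ge m$, and every $u\in M(P)$ has nonempty support in $C$.
\end{claim}

\begin{proof}[Proof of the claim]
Relate $u\in M(P)$ to $x\in C$ if $u\notin M(Px)$. This relation is nonempty and biregular, and each $x$ is related to at most $\varepsilon|M|$ members of $M(P)$. Hence $|C|\ge(1-\varepsilon)/\varepsilon\ge m$, and each $u$ is related to at least one and at most $|C|\varepsilon/(1-\varepsilon)<|C|/2$ members of $C$. Once $C$ is known to be a giant, these lie in the support of $u$.

Next, $C$ is primitive over $P$. Otherwise let $B$ be the block of $x$ in a nontrivial definable partition. Both $[B/P]$ and $[x/PB]$ have size at most $|C|/2$ and are therefore inactive. This gives $M(PBx)=M(P)$, although $x$ is active over $P$.

Let $S\subseteq C$ have at most $7\ell$ members. Any $x$ related to a member of $M(PS)$ is active over $PS$. By the choice of $C$, its class over $PS$ has more than $|C|/2$ members. There is only one such class $C(S)$, and it consists exactly of the active members of $C$. Define $\cl(S)=C\setminus C(S)$.

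The operator $\cl$ is monotone and satisfies $S\subseteq\cl(S)$. If $x\in\cl(S)$ and $y\in\cl(Sx)$, then $M(PSxy)=M(PS)$, so $y\in\cl(S)$. Among pairs from $C(S)$, there is only one type in which each first entry has more than $|C|/2$ partners. Its transpose has the same valency, so this type is symmetric. Thus for $x,y\in C(S)$ we have $y\in\cl(Sx)$ if and only if $x\in\cl(Sy)$. So $\cl$ satisfies the axioms of a matroid on sets of at most $7\ell$ members, which are all that we use.

Every independent set of fewer than $7\ell$ members can be extended, and independent tuples of equal length have the same type over $P$. There are no loops. By primitivity there are no parallel pairs. It remains to show that there is no circuit with at most $3\ell$ members.

Suppose there is one, and take a largest, with $j+1$ members. Then $j\ge2$. Every independent $j$-set can be completed to a circuit. Different $j$-subsets of an independent $2j$-set have different completions, since fundamental circuits are unique. Hence $2^j\le\binom{2j}j\le|C|$, and so $j\le\ell$.

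Let $\{t_1,\dots,t_j,w\}$ be a circuit. Extend $t_1,\dots,t_j$ to an independent tuple by $t'_1,\dots,t'_{j-1}$, and choose $t'_j$ so that $\{t_1,t'_1,\dots,t'_j\}$ is a circuit. Then $I=\{t'_1,\dots,t'_j,t_2,\dots,t_j\}$ is independent and spans~$w$. The fundamental circuit of $w$ in $I$ contains each $t_i$ with $i\ge2$. Indeed, $I\setminus\{t_i\}$ is spanned by $\{t_1,\dots,t_j,t'_1,\dots,t'_{j-1}\}\setminus\{t_i\}$, which does not span $w$. It also contains each $t'_i$, since otherwise $I\setminus\{t'_i\}$ would span $w$ and hence $t_1$. This circuit has $2j$ members, and $j+1<2j\le3\ell$, a contradiction.
\end{proof}

From now on $P$ ranges over the class $\Pi$ of the sequence just constructed, and $C_P$ denotes the corresponding giant. Let $S_P(u)$ be the support of $u\in M$ in $C_P$. It has at most $\ell$ points.

Over a tuple $Q$ of at most $\ell+1$ members of $\Pi$ that includes $P$, the remainder of $C_P$ misses at most $8\ell^4$ points. A uniform $u\in M$ lies in $M(P)$ with probability at least $1-\varepsilon$. Given this, $S_P(u)$ is nonempty and contains each point with probability at most $\ell/|C|$. As $(\ell+1)(\varepsilon+8\ell^5/|C|)\le1/2$, we obtain the following for every $Q=(P_0,\dots,P_\ell)\in\Pi^{\ell+1}$:
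\begin{equation}\label{eq:random}
\Pr_u\big[\text{each } S_{P_i}(u)\text{ is a nonempty subset of the remainder of } C_{P_i}\text{ over }Q\big]\ge1/2.
\end{equation}

Write $P\sim P'$ if the remainders of $C_P$ and $C_{P'}$ over $PP'$ are linked, and let $\beta_{PP'}$ be the link. By Lemma~\ref{la:descent} with $s=8\ell^4$, this holds if and only if their remainders are linked over any tuple $Q$ as above that includes both. So $\sim$ is an equivalence relation. By uniqueness of links, $\beta_{P'P''}\beta_{PP'}=\beta_{PP''}$ on the remainder over $PP'P''$. Let $L$ be the set of equivalence classes.

\begin{claim}
$|L|\le\ell$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose $Q=(P_0,\dots,P_\ell)$ has pairwise inequivalent entries. Choose $u$ as in \eqref{eq:random} and points $x_i\in S_{P_i}(u)$. By Lemmas~\ref{la:link} and~\ref{la:descent}, adding $x_0,x_1,\dots$ to $Q$ one after another leaves the later remainders unchanged and pairwise unlinked. Hence $|[\bar x/Q]|\ge(|C|/2)^{\ell+1}$. On the other hand, $|[u\bar x/Q]|\le2^\ell\ell^{\ell+1}$, a contradiction.
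\end{proof}

\begin{claim}
For $\lambda\in L$ there is a giant $\Omega$ over $\lambda$ that contains a copy of each $C_P$ with $P\in\lambda$. This copy is definable over $P$ and has density at least $1-\theta$, where $\theta=\ell^{-4}$.
\end{claim}

\begin{proof}[Proof of the claim]
The pairs $\xi=(P,x)$ with $P\in\lambda$ and $x\in C_P$ form a class over $\lambda$. For $R\in\lambda$ put $\xi_R=\beta_{PR}(x)$ whenever this is defined. Choose $R,R'\in\lambda$ independently at random. The probability that $x$ lies in the remainder over $PRR'$ is the same for all $x\in C_P$. It is therefore at least $1-14\ell^3/|C|\ge1-\theta$. In that event $\xi_{R'}=\beta_{RR'}(\xi_R)$.

For two pairs $\xi$ and $\xi'$, let $p$ be the probability that $\xi_R$ and $\xi'_R$ are defined and equal. With probability at least $1-2\theta$, this event holds either for both of $R,R'$ or for neither. So $2p(1-p)\le2\theta$, which means $p\le2\theta$ or $p\ge1-2\theta$. Hence the condition $p>1/2$ is an equivalence relation definable over $\lambda$. Let $\Omega$ be the set of its equivalence classes.

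Each $C_P$ embeds into $\Omega$, because links are injective. If $x$ lies in the remainder over $PP'$, then with probability at least $1-\theta$ it lies in the remainder over $PP'R$. So $(P,x)$ is equivalent to $(P',\beta_{PP'}(x))$. A uniform pair gives a uniform member of $\Omega$, and it follows that $C_P$ has density at least $1-\theta$ in $\Omega$. In particular $|\Omega|\le2|C|\le2^\ell$.

Since $\Omega$ is a class over $\lambda$, each fixed member lies in $C_P$ for at least a $1-\theta$ fraction of all $P\in\lambda$. Any two $3\ell$-tuples of distinct members therefore lie in a common $C_P$, and so they have the same type.
\end{proof}

It remains to find supports that do not depend on $P$. Choose $P_0,\dots,P_\ell\in\lambda$ and $u\in M$ independently at random. The remainders of all $C_{P_i}$ over $Q=(P_0,\dots,P_\ell)$ are the same subset of~$\Omega$, as each is a class of density greater than $1/2$. The support of $u$ in this remainder has at most $\ell$ points. In the event \eqref{eq:random} it contains the $\ell+1$ nonempty sets $S_{P_i}(u)$, so two of them intersect.

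Consequently there is $u$ such that $S_P(u)\cap S_{P'}(u)\neq\emptyset$ with probability at least $1/(2\ell^2)$ for independent $P,P'\in\lambda$. Put $q(x)=\Pr_P[x\in S_P(u)]$ for $x\in\Omega$. Then $\sum q(x)\le\ell$ and $\sum q(x)^2\ge1/(2\ell^2)$. The set $\{x\mid q(x)\ge1/(2\ell^3)\}$ is thus nonempty and has at most $2\ell^4$ points. It is definable over $\lambda u$, so $u$ has nonempty support in $\Omega$. Since $M$ is a single class, the same holds for every $u\in M$ and a suitable~$\lambda$.

Finally, each entry of $P$, and each point of $C_P$, is definable over the preceding entries from one member of $M$. This gives the last assertion of (b).
\end{proof}

\section{Frames}\label{sec:frames}

We return to the system of winning positions for $\mathcal G$. Let $m\ge\ell^8$ be least such that $h=m^4$ is at least $C_0(k+\ell^{32})$, where $C_0$ is a sufficiently large absolute constant. Put $\mu=2\ell h$ and $W=C_0h\ell^4$.

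\begin{definition}\label{def:frame}
A \emph{frame} is a sequence of objects $e_1,\dots,e_t$, all definable from one $W$-tuple of vertices, in which each step is of one of the following kinds. Write $F$ for the prefix before the step $e$, and $D=[e/F]$.
\begin{itemize}
\item In a \emph{normal step}, $D$ is normal and its group is simple, but not $\Alt(j)$ with $j>\mu$. Moreover, $D$ kills no remainder of a giant opened earlier in the frame.
\item In a \emph{pick}, either $D$ is the remainder of a giant opened earlier in the frame, or $D$ is a giant with more than $\mu$ points that is linked to no such remainder. In the latter case the step \emph{opens}~$D$.
\end{itemize}
We require that there are at most $\ell$ picks.
\end{definition}

By Lemmas~\ref{la:link} and~\ref{la:kill}, a giant opened in a frame has a remainder over every later prefix, with at least $\mu-\ell$ points. Being a frame depends only on the type.

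\begin{lemma}\label{la:frames}
For every vertex $v$ there is a frame $F$ with $v\in\dcl(F)$.
\end{lemma}

\begin{proof}
We extend a frame $F$ in rounds. Each round at least halves $|[v/F]|$ and makes at most one pick, so at most $\ell$ rounds are needed. If $|[v/F]|>1$, take a coarsest definable partition of $[v/F]$ with at least two blocks. The blocks form a primitive class $M$. Let $u$ be the block of $v$, and apply Theorem~\ref{thm:primitive}.

In case (a), the class of the base is normal with a group of order at most $2^{\ell h}$. Append the objects given by (G2). An alternating composition factor has degree at most $\ell h<\mu-\ell$, so by Lemma~\ref{la:kill} these are normal steps. Afterwards $u$ is definable, and the class of $v$ has been halved.

In case (b), first treat an enumeration of $L$ in the same way, and call the new frame $F$ again. The group involved is contained in $\Sym(\ell)$, so $\Omega$ is still a giant. Let $x$ be a point in the support of~$u$. Then $|[x/Fv]|\le\ell$. By \eqref{eq:product}, the class of $v$ is halved once $x$ becomes definable. There are three cases.
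\begin{itemize}
\item If $\Omega$ is linked to the remainder of an opened giant, pick the image of $x$.
\item If not, and $|\Omega|>\mu$, open $\Omega$ by picking $x$.
\item Otherwise apply (G2) to an enumeration of $\Omega$, whose group is $\Alt(\Omega)$ or $\Sym(\Omega)$. This gives at most one step of order $2$, followed by a step with group $\Alt(\Omega)$ and class $D$. The first step kills no giant and, by Lemma~\ref{la:descent}, creates no link. If the second killed the remainder of an opened giant, then both this remainder and $\Omega$ would be linked to $\Omega_D$, which is excluded.
\end{itemize}
Each round needs $O(\mu\ell^2)$ new vertices to represent its objects, so $W$ vertices suffice in total.
\end{proof}

We now study how different frames interact. A \emph{site} is a pair $(F,D)$ such that some frame continues $F$ by a normal step with class $D$. It is \emph{abelian} or \emph{nonabelian} according to its group. An \emph{opened giant} is a pair $(F,\Omega)$ such that some frame opens $\Omega$ right after $F$.

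A \emph{position} is the set of all prefixes of at most $h$ frames. As a parameter it stands for all their entries. We write $F\cup F'$ for the position generated by $F$ and $F'$. A position can be built from any subposition by adding steps one at a time, each after its own prefix. It has at most $\ell h$ picks.

\begin{lemma}\label{la:position}
Let $P$ be a position. The following statements hold for all opened giants and all sites whose prefixes belong to $P$.
\begin{enumerate}
\item\label{it:rem} Every opened giant has a remainder over $P$. As steps are added, only a pick can remove a point from the remainder. It removes one point if the remainder it is taken from is linked to this one, and none otherwise.
\item\label{it:alive} For every site $(F,D)$, either $D$ is a single class over $P$ or $D\subseteq\dcl(P)$. We call the site \emph{alive} or \emph{dead}, respectively. Only a normal step can change it from alive to dead.
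\item\label{it:nokill} A site that is alive over $P$ kills no remainder of an opened giant over $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|P|$. For (\ref{it:rem}) and (\ref{it:alive}), let $F$ be the prefix of the giant or site. There is nothing to show if $P$ is generated by $F$. Otherwise $P$ arises from a position $P_0\ni F$ by adding a step~$e$. By induction, $[e/P_0]$ is a singleton, the class of a site that is alive, or the remainder of an opened giant. A singleton changes nothing.

If $e$ is a normal step, then (\ref{it:rem}) follows from (\ref{it:nokill}) for $P_0$, and (\ref{it:alive}) follows from (G1) and simplicity. If $e$ is a pick, then (\ref{it:rem}) follows from Lemma~\ref{la:link}. For (\ref{it:alive}), suppose $(F,D)$ is alive over $P_0$ and let $d\in D$. By (\ref{it:nokill}), $[e/P_0]$ remains a single class over $P_0d$. By \eqref{eq:product}, $D$ remains a single class over $P_0e$.

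All remainders have at least $\mu-\ell h=\ell h$ points. So we can apply Lemma~\ref{la:descent} with $s=\ell$ one step at a time, which gives the following.
\begin{quote}
$(\ast)$ The remainders of two opened giants are linked over $P$ if and only if they are linked over any subposition containing their prefixes. The same holds if one of the giants is $\Omega_D$, for a site that is alive over $P$ and has group $\Alt(j)$ with $\ell h\le j\le 2^\ell$.
\end{quote}

For (\ref{it:nokill}), suppose that $(F',D)$ is alive over $P$ and kills the remainder of $(F,\Omega)$. By Lemma~\ref{la:kill}, its group is $\Alt(j)$, where $j$ is the size of this remainder, and the remainder is linked to $\Omega_D$. By $(\ast)$, the remainder of $\Omega$ over $F\cup F'$ is also linked to $\Omega_D$. By the definition of frames, $j\le\mu<|\Omega|$. Thus some pick in $F'$ removes a point of $\Omega$. It is taken from a giant $\Omega''$ opened in $F'$.

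Over $F\cup F'$, the remainder of $\Omega''$ is linked to that of $\Omega$, and hence to $\Omega_D$. By $(\ast)$ it is already linked to $\Omega_D$ over $F'$. But then $D$ kills the remainder of $\Omega''$ over $F'$, contrary to the definition of a normal step.
\end{proof}

Call two opened giants $(F,\Omega)$ and $(F',\Omega')$ \emph{equivalent} if their remainders over $F\cup F'$ are linked.

\begin{lemma}\label{la:giant-equiv}
This is an equivalence relation. The links between equivalent opened giants are bijections between the whole giants, and they are compatible with composition. Over a position, the points of an opened giant outside its remainder are exactly the images of the picks taken from equivalent giants.
\end{lemma}

\begin{proof}
For transitivity, compose the links over the union of three prefixes and apply $(\ast)$.

Let $(F,\Omega)$ and $(F',\Omega')$ be equivalent. Suppose a pick in $F'$ removes a point from $\Omega$. It is taken from a giant opened in $F'$ that is equivalent to $(F,\Omega)$, and hence to $(F',\Omega')$. This contradicts the condition for opening $\Omega'$. So equivalent giants lose no points over the union of their prefixes. Compatibility follows from the uniqueness of links. The last assertion follows from Lemma~\ref{la:position}(\ref{it:rem}) and~$(\ast)$.
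\end{proof}

Let $(F,D)$ and $(F',D')$ be nonabelian sites that are both alive over a position $P$. Then $\Gamma(D\cup D'/P)$ is either the direct product of their groups or the graph of an isomorphism between them. In the second case we say that the sites are \emph{tied} over $P$. This means that members of $D$ and $D'$ define each other over~$P$. Call the sites \emph{equivalent} if they are alive and tied over $F\cup F'$.

\begin{lemma}\label{la:site-equiv}\leavevmode
\begin{enumerate}
\item\label{it:tied} Nonabelian sites that are alive and tied over some position are equivalent.
\item\label{it:dead} A nonabelian site that is dead over $P$ is equivalent to the site of a step of $P$.
\item Equivalence of nonabelian sites is an equivalence relation, and the associated group isomorphisms are compatible with composition.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, suppose that $\Gamma(D\cup D'/P_0)$ is the direct product $T\times T'$ and that both sites stay alive when a step $e$ is added. We show that the group does not change. If $e$ is a normal step, then by (G1) the new group is a normal subgroup of $T\times T'$ that projects onto both factors. So it is the whole product.

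Let $e$ be a pick from a remainder $R$. The class $D\times D'$ is normal. If it killed $R$, then by Lemma~\ref{la:kill} the kernel of the action of $T\times T'$ on $R$ would be $T$ or $T'$. One of the two sites alone would then kill $R$, contrary to Lemma~\ref{la:position}(\ref{it:nokill}). So by \eqref{eq:product}, $D\times D'$ remains a single class over $P_0e$.

For the second statement, consider the normal step at which the site dies. By (G1), the group of the site is a quotient of the simple group of this step. So that step is nonabelian, and the two sites are alive and tied just before it. Apply the first statement.

For the third, let $a,a',a''$ be sites with prefixes $F,F',F''$, where $a'$ is equivalent to both $a$ and $a''$. We claim that $a'$ is alive over $Q=F\cup F'\cup F''$. It is alive over $F'\cup F''$. If it died while the steps of $F$ are added, it would be equivalent to the site of a step of $F$, as above. It would then be dead over $F\cup F'$, which it is not. So all three sites are alive and tied over $Q$, and $a$ is equivalent to $a''$ by the first statement. The three isomorphisms are induced by a single group acting on the three classes, so they are compatible.
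\end{proof}

\section{Removing the nonabelian factors}\label{sec:removal}

We make the following choices in each graph of $\mathcal G$. The choices in different graphs need not be related in any way.

In each equivalence class of opened giants, number the points of one member $\Omega$ by $1,\dots,|\Omega|$, and transport the numbering along the links. In each equivalence class of nonabelian sites, choose a Sylow $2$-subgroup of the group of one member, and transport it along the isomorphisms. By Lemmas~\ref{la:giant-equiv} and~\ref{la:site-equiv}, the resulting choices agree for any two equivalent giants or sites.

These choices give \emph{colors} to the steps of a frame. The color of a pick is its number. Abelian steps all have the same color. The color of a nonabelian step $d$ at a site $(F,D)$ with chosen subgroup $S$ is the set
\[\{\tp(F,d,\gamma d)\mid\gamma\in S\}.\]

We now define a second type system. The universe for a graph consists of all pairs $(F,v)$, where $F$ is a frame and $v\in\dcl(F)$ is a vertex. Two tuples of at most $h$ such pairs have the same \emph{new type} if they have the same type in the original system and corresponding steps have the same colors.

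\begin{lemma}\label{la:new}
The new types form an $h$-system.
\end{lemma}

\begin{proof}
Condition (T1) is clear. For (T2) it suffices to show that the number of extensions of a tuple by a pair of a prescribed new type depends only on the new type of the tuple. We add the frame one step at a time. Let $P$ be the current position. By Lemma~\ref{la:position}, the original type determines which of the following cases applies to the next step, whose original type and color are prescribed.

\emph{An abelian step from $D$.} The number of choices is $|D|$ if the site is alive and $1$ if it is dead.

\emph{A nonabelian step at a site $(F,D)$ that is alive.} Let $T=\Gamma(D/F)$. The map $\gamma\mapsto\tp(F,d,\gamma d)$ identifies $T$ with a group of types that depends only on $\tp(F,d)$. Replacing $d$ by $\delta d$ replaces the color by the image of $\delta^{-1}S\delta$. By Sylow's theorem, each Sylow $2$-subgroup of the group of types is the color of exactly $|N_T(S)|$ members of $D$. No other colors occur.

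\emph{A nonabelian step at a site $(F,D)$ that is dead.} There is one candidate $d$. By Lemma~\ref{la:site-equiv}(\ref{it:dead}), the site is equivalent to the site $(F',D')$ of a step $d'$ of $P$. The color of $d$ consists of the types $\tp(F,d,\gamma d)$ for those $\gamma\in\Gamma(D\cup D'/F\cup F')$ for which $\tp(F',d',\gamma d')$ belongs to the color of $d'$. So it is determined by the original type and the color of $d'$.

\emph{A pick from the remainder over $P$.} By Lemma~\ref{la:giant-equiv}, the remainder contains exactly one point for each number not used by a pick of $P$ from an equivalent giant. It contains no point for any other number.

\emph{A pick outside the remainder over $P$.} There is one candidate. It is the image of a pick of $P$ identified by the original type, and it has the same number.

In every case the number of choices depends only on the original type and the colors so far. The final vertex is definable from the frame.
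\end{proof}

Prefixes of frames are objects of the new system. So are all vertices, by Lemma~\ref{la:frames}. Each of them is represented by a single element of the new universe, and their new types determine their original types.

\begin{lemma}\label{la:solvable}
In the new system, $\Gamma(N/A)$ is solvable for every set $N$ that is definable over $A$ and has a base. In particular, the new system has no giants.
\end{lemma}

\begin{proof}
Choose frames that represent the base. Add their prefixes to the parameters one at a time, each after its predecessor. At the end the group of $N$ is trivial. By (G1), it suffices to show that each added prefix $(F,e)$ has a normal class with a solvable group over the current parameters.

These parameters include $F$. So the conjugates of $(F,e)$ have the form $(F,e')$, where $e'$ has the same original type over $F$ and the same color as $e$. For a pick this forces $e'=e$. For a normal step at the site $(F,D)$, the conjugates define each other, so the class is normal. An element of its group preserves the original types of pairs. It therefore agrees with the element $\gamma$ of the original group $T=\Gamma(D/F)$ that has the same effect on $e$. If $T$ is abelian we are done. Otherwise $e$ and $\gamma e$ have the same color, so $\gamma\in N_T(S)$. This group is solvable by Theorem~\ref{thm:groups}(\ref{it:ft}).

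Finally, a set of five points of a giant is an object, and over this object the five points have the group $\Sym(5)$. So there are no giants.
\end{proof}

We can now assemble the solvable group and Duplicator's strategy.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work in the new system. For each type of vertices, choose a maximal chain of definable equivalence relations on its class, from the universal relation down to equality. These relations are specified by types of pairs, so we can use the same chains in all graphs. Call their equivalence classes \emph{blocks}.

If a block $B$ is not on the last level, then its blocks on the next level form a class $M_B$ over $B$. This class is primitive, because a nontrivial definable partition would lengthen the chain. Apply Theorem~\ref{thm:primitive} with $\ell^8$ in place of $m$. By Lemma~\ref{la:solvable}, case (b) is impossible. So $M_B$ has a base of length at most $\ell^{32}$, and $\Gamma(M_B/B)$ is solvable.

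For blocks $B$ and $B'$ on the same level of the same chain, let $\Lambda_{B,B'}$ be the set of type-preserving bijections $M_B\to M_{B'}$ obtained from the images of a base. These sets are closed under composition and inversion, and $\Lambda_{B,B}=\Gamma(M_B/B)$.

For $G,H\in\mathcal G$, let $\Lambda_{G,H}$ consist of the bijections $f\colon V(G)\to V(H)$ that preserve vertex types, map blocks to blocks on the same level, and induce a member of $\Lambda_{B,f(B)}$ on every $M_B$. These sets are again closed under composition and inversion. The group $\Lambda_{G,G}$ is solvable. Indeed, its kernels on the successive levels of blocks form a normal series, and each factor embeds into a direct product of groups $\Gamma(M_B/B)$.

Duplicator maintains the invariant that the pebbled tuples have the same new type. This ensures that they define a partial isomorphism. Let $\bar u\equiv\bar u'$ be the tuples that stay on the board after Spoiler lifts a pair. She constructs $f\in\Lambda_{G,H}$ from the top down, keeping
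\[\bar uB\equiv\bar u'f(B)\quad\text{for every block }B.\]
The top blocks are definable without parameters and are matched by type. Given $B'=f(B)$, she chooses a base $\bar b$ of $M_B$ and a tuple $\bar b'$ with $\bar uB\bar b\equiv\bar u'B'\bar b'$. She maps $M_B$ by the resulting member of $\Lambda_{B,B'}$. Every $x\in M_B$ has some counterpart over $\bar u'B'\bar b'$, and this counterpart can only be $f(x)$. So the displayed condition holds on the next level. On the last level it says that $\bar uv\equiv\bar u'f(v)$ for all vertices $v$. Thus the invariant survives every choice of Spoiler.

In particular, each $\Lambda_{G,H}$ is nonempty. Fix $G_0\in\mathcal G$ and identify each $V(G)$ with $V=V(G_0)$ by a member of $\Lambda_{G_0,G}$. Then every $\Lambda_{G,H}$ becomes the solvable group $\Gamma=\Lambda_{G_0,G_0}$.

It remains to count pebbles. In the new system we considered $O(k+\ell^{32})$ elements at a time. This is within the bound $h$ if $C_0$ is large enough. In the original system, Lemma~\ref{la:frames} considered one frame and $O(h\ell^3)$ further vertices. The other arguments of Sections~\ref{sec:frames} and~\ref{sec:removal} considered a position and $O(\ell^9)$ further objects, each represented by $O(W)$ vertices. So it suffices that $K$ is a large enough multiple of $hW=O(h^2\ell^4)$. Since $h=O(k+\ell^{32})$, this holds for $K\ge k^2(\log n)^c$ with a suitable constant $c$.
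\end{proof}

\section{Discussion}

We have shown that every failure of the Weisfeiler-Leman algorithm above polylogarithmic dimension can be realized inside a solvable permutation group. A construction may well use nonabelian simple groups, large symmetric sets or exceptional regular structures. Up to the loss in Theorem~\ref{thm:main}, Duplicator never needs more than their solvable subgroups.

The theorem concerns the existence of a strategy and is not an isomorphism test. The numberings and Sylow subgroups are chosen arbitrarily in each graph. If the construction is applied to two isomorphic graphs, the resulting group need not contain an isomorphism between them.

We made no attempt to optimize the exponent $c$. The factor $k^2$ arises because a giant must either be too large for $h$ frames to exhaust or be pebbled completely. It would be interesting to know whether a linear dependence on $k$ is possible. Another question is whether the factor $(\log n)^c$ can be removed. A construction that escapes solvable groups in constant dimension would be different from the CFI construction in the sense that Neuen and Schweitzer asked for, and our theorem leaves room for it.

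Finally, the group $\Gamma$ may have many abelian layers and involve many primes. We do not know whether every hard pair of graphs contains, in a suitable sense, a single system of linear equations over one prime field that is by itself hard for the pebble game.

\end{document}
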